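# Analytic dependence of the Martin kernel on the metric, and Sullivan's conjecture near hyperbolic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Martin kernel, the harmonic measure and the stochastic entropy of a closed negatively curved manifold depend real analytically on the metric. We then prove the two rigidity conjectures for harmonic measure in a neighbourhood of every closed real hyperbolic metric of dimension at least three. In such a neighbourhood, harmonic measure is singular with respect to both the visual and the Patterson–Sullivan measure unless the curvature is constant.

## 1. Introduction

Let $(M,g)$ be a closed connected negatively curved $n$-manifold, with universal cover $X$ and deck group $\Gamma$. The boundary $\partial X$ carries three natural measure classes: the visual (Lebesgue) class, the Patterson–Sullivan class, and the harmonic class. The last is the class of the exit distributions $\nu_x$ of Brownian motion.

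Conjectures of Katok, Ledrappier and Sullivan assert that two of these classes coincide only if $g$ is locally symmetric; see [K1, Su, L1, Yu]. The harmonic and Patterson–Sullivan classes coincide exactly when equality holds in Guivarc'h's inequality $\mathsf h\le \mathsf l\,\mathsf v$ [L1]. Here $\mathsf h$ and $\mathsf l$ are the stochastic entropy and the linear drift of the diffusion generated by $\Delta=\operatorname{div}\nabla$, and $\mathsf v$ is the volume entropy.

### Previous results

*Rigidity.* For surfaces the conjectures were proved by Katok and Ledrappier [K1, K2, L1]. For $n\ge3$, the pair visual/Patterson–Sullivan was treated infinitesimally at real hyperbolic metrics by Flaminio [Fl], and locally near real and complex hyperbolic metrics by Humbert [H]. A proof for this pair in full generality is announced in [O].

For the two pairs involving harmonic measure, rigidity in dimension $n\ge3$ was known under stronger hypotheses. For example, if the visual and harmonic measures are *equal* at every point, then horospheres have constant mean curvature [Yu], and $g$ is locally symmetric by [FL, BFL, BCG]. To my knowledge, no local rigidity theorem was known under the conjectured hypothesis on measure classes.

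*Regularity.* Ledrappier and Shu [LS], motivated by these conjectures, proved that $\mathsf h$ is $C^1$ along $C^3$ curves of negatively curved $C^3$ metrics. They also proved that the harmonic measure
$$\omega_g=\operatorname{vol}_g(M)^{-1}\,d\nu^g_x(\xi)\,d\operatorname{vol}_g(x)\qquad\text{on }(X\times\partial X)/\Gamma$$
is $C^{m-2}$ along $C^m$ curves. They left higher regularity of $\mathsf h$ for later work, identifying the regularity of the Martin kernel as the obstacle. Variations on surfaces are studied in [BEH]. For finitely supported random walks on hyperbolic groups, Gouëzel [Go] proved that the entropy is analytic.

### New results

**Theorem 1.** Let $(M,g_0)$ be a closed real hyperbolic manifold of dimension $n\ge3$. There are $m\in\mathbb N$ and $\varepsilon_0>0$ such that, for every smooth metric $g$ with $\|g-g_0\|_{C^m}<\varepsilon_0$, the following are equivalent:

1. the harmonic and Patterson–Sullivan classes are not mutually singular, that is, $\mathsf h=\mathsf l\,\mathsf v$;
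2. the harmonic and visual classes are not mutually singular;
3. $g$ has constant curvature.

We prove a quantitative form of this in Section 5. The global conjectures, and their local versions at the other rank one metrics, are not settled here. The next theorem holds at every negatively curved metric.

**Theorem 2.** Let $g_0$ be any negatively curved $C^3$ metric on a closed connected manifold. The maps
$$g\mapsto(\log k^g_\xi)_{\xi\in\partial X}\in\mathcal E,\qquad g\mapsto\omega_g\in(\mathcal H^0)^*,\qquad g\mapsto\mathsf h(g)$$
extend holomorphically to a neighbourhood of $g_0$ in the space of complex symmetric $2$-tensors of class $C^2$. Here $k^g_\xi$ is the Martin kernel, and $\mathcal E,\mathcal H^0$ are the Hölder spaces defined in Section 3. In particular, $\mathsf h$ is real analytic on the space of negatively curved $C^3$ metrics.

### Method

The starting idea comes from Bauer, Bruveris, Harms and Michor [BBHM]. They let the Laplacian vary in a complex Banach space and control the perturbation on two scales at once. Uniform bounds then make nonlocal functions of the Laplacian holomorphic, with no loss of regularity.

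Their theorem does not apply to the Martin kernel, but the principle does. Our two scales are an unweighted Hölder norm and a Hölder norm weighted by the distance to a geodesic. Cauchy's estimates then give a Taylor expansion of the periods of harmonic measure that is uniform over all closed geodesics. At a hyperbolic metric we compute its linear term exactly.

The final passage from linear to local rigidity follows Guillarmou and Lefeuvre [GuL]. The linearization of the unstable Jacobian goes back to Flaminio [Fl].

## 2. A weighted linear estimate

In Sections 2 and 3, $g_0$ is any negatively curved $C^3$ metric, scaled to have curvature at most $-1$. Unlabelled objects refer to $g_0$. Put $N=n-1$ and fix $o\in X$. We write $(y|\xi)_x$ for the Gromov product. The boundaries of the different $\Gamma$-invariant metrics are identified in the usual way.

Let $G$ be the Green function of $-\Delta$ on $X$, and put $\hat G=\min(G,1)$. Let $k_\xi(x)=\lim_{y\to\xi}G(x,y)/G(o,y)$. We use the following classical results of Anderson–Schoen and Ancona [AS, A].

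**(F1)** The function $k_\xi$ is the unique positive harmonic function that equals $1$ at $o$ and tends to $0$ at every point of $\partial X\setminus\{\xi\}$. Moreover $d\nu_x(\xi)=k_\xi(x)\,d\nu_o(\xi)$.

**(F2)** If $p$ is within distance $D$ of $[x,y]$, then $\hat G(x,y)\asymp\hat G(x,p)\hat G(p,y)$. If $p$ is within distance $D$ of $[x,\xi)$, then $k_\xi(x)\asymp\hat G(x,p)k_\xi(p)$. The constants depend only on $D$ and $g_0$.

**(F3)** There are $C,\theta>0$ such that, for $d(x,x')\le2$ and $d(x,y)\ge3$,
$$\left|\frac{G(x',y)}{G(x,y)}-\frac{k_\xi(x')}{k_\xi(x)}\right|\le Ce^{-\theta(y|\xi)_x}.$$
This is the Hölder form of the boundary Harnack inequality, applied to $G(x',\cdot)/G(x,\cdot)$ on nested cones around $[x,\xi)$.

We also use two elementary bounds. Laplacian comparison gives $G(x,y)\le Ce^{-Nd(x,y)}$ for $d(x,y)\ge1$. For $d(x,y)\le3$ we have $G+|d_xG|\le Cd(x,y)^{1-n}$.

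Fix $\kappa=\min(\theta,1)/2$. Call a positive function $W$ on $X$ *admissible* if $\log W$ is $\kappa$-Lipschitz. Examples are $W=1$ and
$$W_{\xi\eta}=(\cosh r)^{-\kappa},$$
where $r$ is the distance to the geodesic with endpoints $\xi\neq\eta$.

**Lemma 3.** Let $W=W_{\xi\eta}$. Then $\int G(x,y)W(y)\,dy\le\frac2\kappa W(x)$, and every harmonic function that is $O(W)$ vanishes.

*Proof.* Comparison gives $\Delta r\ge\tanh r+(N-1)\coth r$. Hence
$$\Delta W\le-\kappa(N-\kappa\tanh^2r)W\le-\tfrac\kappa2W .$$
It follows that $e^{t\Delta}W\le e^{-\kappa t/2}W$. Integration in $t$ gives the first claim. The second follows because $X$ is stochastically complete, so $e^{t\Delta}$ fixes bounded harmonic functions. ∎

For a function or $1$-form $f$ on $X$, set
$$\|f\|_{j,W}=\sup_{x\in X}W(x)^{-1}\|f\|_{C^{j,1/2}(B(x,1))},$$
where Hölder norms are computed in the lifts of a finite atlas of $M$. The Harnack and Schauder estimates bound $\|d\log k_\xi\|_{1,1}$ uniformly in $\xi$. Define
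$$A_\xi w=k_\xi^{-1}\Delta(k_\xi w)=\Delta w+2\langle d\log k_\xi,dw\rangle .$$

**Lemma 4.** If $\|f\|_{0,1}<\infty$, then $A_\xi w=f$ has a solution with bounded gradient, unique up to a constant. For every admissible $W$,
$$\|dw\|_{1,W}\le C\|f\|_{0,W},$$
with $C$ independent of $\xi$ and $W$.

*Proof.* Write $k=k_\xi$ and $K(x,y)=d_x\big[G(x,y)k(y)/k(x)\big]$. We claim that
$$\int_X|K(x,y)|\,e^{\kappa d(x,y)}\,dy\le C\tag{1}$$
uniformly in $x$ and $\xi$.

The region $d(x,y)\le3$ is handled by the local bounds on $G$ and Harnack's inequality. Suppose $d(x,y)\ge3$. Let $j=\lfloor(y|\xi)_x\rfloor$, and let $p_j\in[x,\xi)$ be at distance $j$ from $x$. This point is at uniformly bounded distance from all three sides of the triangle $x,y,\xi$. Three applications of (F2) give
$$G(x,y)k(y)/k(x)\le C\hat G(p_j,y)^2 .$$
The difference in (F3) is harmonic in $x'$, so the interior gradient estimate gives
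$$|d_x\log G(x,y)-d\log k(x)|\le Ce^{-\theta j}.$$
Thus $|K(x,y)|\le Ce^{-\theta j}\hat G(p_j,y)^2$. Since $d(x,y)\le j+d(p_j,y)$, the remaining part of (1) is at most
$$C\sum_{j\ge0}e^{-(\theta-\kappa)j}\int_X\hat G(p_j,y)^2e^{\kappa d(p_j,y)}\,dy .$$
Since $N\ge2\kappa$, each integrand is at most $CG(p_j,y)e^{-\kappa d(p_j,y)}$. Lemma 3, applied to any geodesic through $p_j$, bounds these integrals uniformly. This proves (1).

Take compactly supported cutoffs $\chi_R$, equal to $1$ on $B(o,R)$, with $\|\chi_R\|_{2,1}\le C$. The function $w_R=-k^{-1}G(k\chi_Rf)$ solves $A_\xi w_R=\chi_Rf$, and $dw_R$ is bounded uniformly in $R$ by (1). By Schauder estimates, a subsequence of $w_R-w_R(o)$ converges to a solution with bounded gradient.

Now let $w$ be any solution with bounded gradient. Since $\chi_Rw$ has compact support,
$$d(\chi_Rw)(x)=-\int K(x,y)A_\xi(\chi_Rw)(y)\,dy .$$
We have $|A_\xi(\chi_Rw)|\le C_w(1+d(o,\cdot))$. By (1) and dominated convergence,
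$$dw(x)=-\int K(x,y)f(y)\,dy .$$
This proves uniqueness. Together with (1), it also gives $|dw|\le C\|f\|_{0,W}W$. The Schauder estimate for $w-w(x)$ on $B(x,2)$ finishes the proof. ∎

## 3. Proof of Theorem 2

A family $f=(f_\xi)_{\xi\in\partial X}$ of complex functions or $1$-forms is *equivariant* if $\gamma^*f_{\gamma\xi}=f_\xi$ for all $\gamma\in\Gamma$. Set
$$|||f|||_j=\sup_\xi\|f_\xi\|_{j,1}+\sup_{\xi\ne\eta}\|f_\xi-f_\eta\|_{j,W_{\xi\eta}} .$$

Let $\mathcal H^j$ be the Banach algebra of equivariant families of functions with $|||f|||_j<\infty$. Since $W_{\xi\eta}(x)\asymp e^{-\kappa(\xi|\eta)_x}$, its elements are Hölder functions on $(X\times\partial X)/\Gamma$.

Let $\mathcal E$ be the Banach space of families $u=(u_\xi)$ of functions, each taken modulo constants, such that $du$ is equivariant and $\|u\|_{\mathcal E}:=|||du|||_1<\infty$. Letting $y\to\eta$ in (F3) and using Schauder estimates shows that $u^0=(\log k_\xi)_\xi$ belongs to $\mathcal E$.

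### The Martin kernel

For a complex symmetric tensor $g$ that is $C^2$-close to $g_0$, define $\Delta_g$ by the usual coordinate formula. Put
$$\mathcal F(g,u)=\Delta_gu+g^{-1}(du,du)=e^{-u}\Delta_ge^u .$$
The coefficients are rational functions of $g$ and its first derivatives. So $\mathcal F$ is holomorphic in $g$ and $u\in\mathcal E$, with values in $\mathcal H^0$. We have $\mathcal F(g_0,u^0)=0$, and the derivative in $u$ at this point is $w\mapsto(A_\xi w_\xi)_\xi$.

This derivative is an isomorphism $\mathcal E\to\mathcal H^0$. Indeed, given $f\in\mathcal H^0$, solve $A_\xi w_\xi=f_\xi$ by Lemma 4 with $W=1$. Uniqueness gives injectivity and the equivariance of $dw$. Moreover,
$$A_\xi(w_\xi-w_\eta)=f_\xi-f_\eta-2\langle du^0_\xi-du^0_\eta,dw_\eta\rangle .$$
Lemma 4 with $W=W_{\xi\eta}$ now gives $\|w\|_{\mathcal E}\le C|||f|||_0$.

The holomorphic implicit function theorem yields a holomorphic map $g\mapsto u(g)\in\mathcal E$ near $g_0$ with $\mathcal F(g,u(g))=0$. After shrinking its domain, the map is bounded and $|du_\xi(g)-du^0_\xi|\le\frac12$ everywhere. By local uniqueness, $u(g)$ is real when $g$ is real.

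Let $g$ be a negatively curved $C^3$ metric in this domain, and normalize $u_\xi(g)(o)=0$. Then $e^{u_\xi(g)}$ is positive and $g$-harmonic. On the set $\{y:(y|\xi)_o\le R\}$, (F2) gives $k_\xi(y)\le C_Re^{-Nd(o,y)}$. Hence, on this set,
$$e^{u_\xi(g)(y)}\le C_Re^{-d(o,y)/2}.$$
So $e^{u_\xi(g)}$ vanishes on $\partial X\setminus\{\xi\}$. By (F1) for $g$,
$$u_\xi(g)=\log k_\xi^g .\tag{2}$$

### The harmonic measure

Consider the holomorphic family of operators
$$B_g:(\mathcal H^2/\mathbb C)\oplus\mathbb C\to\mathcal H^0,\qquad B_g(w,c)=\Delta_gw+c .$$
We show that $B_{g_0}$ is bijective. This is a variant of Ledrappier's spectral gap theorem [L3], and we give a direct proof.

Suppose $\Delta w+c=0$. Then $w_\xi-w_\eta$ is harmonic and $O(W_{\xi\eta})$, so it vanishes by Lemma 3. Thus $w$ is a function on $M$. It follows that $c=0$ and that $w$ is constant.

Given $f\in\mathcal H^0$, put $D_{\xi\eta}=-G(f_\xi-f_\eta)$. For $\xi\neq\eta$, Lemma 3 and Schauder estimates give $\|D_{\xi\eta}\|_{2,W_{\xi\eta}}\le C|||f|||_0$. Fix $\zeta\in\partial X$ and $\chi\in C_c^\infty(X)$ with $\sum_\gamma\chi\circ\gamma^{-1}=1$, and set
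$$w_\xi=\sum_{\gamma\in\Gamma}(\chi\circ\gamma^{-1})\,D_{\xi,\gamma\zeta}.$$
This family is equivariant and satisfies $w_\xi-w_\eta=D_{\xi\eta}$. Hence $w\in\mathcal H^2$, and $f_\xi-\Delta w_\xi$ does not depend on $\xi$. This difference is therefore a $C^{0,1/2}$ function on $M$, and so equals $\Delta\psi+c$ with $\psi\in C^{2,1/2}(M)$. This proves surjectivity.

Consequently $B_g^{-1}$ exists and is holomorphic near $g_0$.

For a negatively curved $C^3$ metric $g$ and $w\in\mathcal H^2$, consider the vector field
$$Z(x)=\int\big(\nabla^gw_\xi-w_\xi\nabla^g\log k^g_\xi\big)(x)\,d\nu_x^g(\xi).$$
It descends to $M$, and by (F1) its divergence is $\int\Delta_gw_\xi\,d\nu^g_x(\xi)$. Thus $\omega_g(\Delta_gw)=0$. So $\omega_g(f)$ is the second component of $B_g^{-1}f$, and $g\mapsto\omega_g$ extends holomorphically.

### The entropy

Kaimanovich's formula [Kai] and (2) give
$$\mathsf h(g)=\omega_g\big(g^{-1}(du(g),du(g))\big).$$
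The right side is holomorphic in $g$. This proves Theorem 2. ∎

## 4. Periods near a hyperbolic metric

Let $\gamma\in\Gamma\setminus\{1\}$, with attracting fixed point $\gamma^+$. Let $L_g(\gamma)$ be the length of the corresponding closed geodesic, and let $J_g(\gamma)$ be the logarithm of its unstable Jacobian. Define
$$P_g(\gamma)=\log k^g_{\gamma^+}(\gamma x)-\log k^g_{\gamma^+}(x),$$
which is independent of $x$. We use the following standard fact; see [L1, L2].

**(F4)** The visual, Patterson–Sullivan and harmonic classes correspond to Gibbs states of Hölder potentials of pressure zero, with periods $-J_g$, $-\mathsf v(g)L_g$ and $-P_g$. Two of these classes are equal if their periods agree for every $\gamma$, and are mutually singular otherwise.

The functions $J_g$, $\mathsf v(g)L_g$ and $P_g$ are unchanged by rescaling $g$. They are also unchanged by diffeomorphisms isotopic to the identity.

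From now on $g_0$ has curvature $-1$ and $n\ge3$. Write $L_0=L_{g_0}(\gamma)$, so that $P_{g_0}(\gamma)=J_{g_0}(\gamma)=NL_0$. For a symmetric $2$-tensor $S$, let $\int_\gamma S$ be the integral of $S(\dot\gamma,\dot\gamma)$ over the closed unit speed $g_0$-geodesic.

In Fermi coordinates around the axis of $\gamma$,
$$g_0=dr^2+\cosh^2r\,dt^2+\sinh^2r\,d\vartheta^2,\qquad\vartheta\in S^{N-1}.$$
The map $\gamma$ sends $t$ to $t+L_0$ and acts orthogonally on $\vartheta$.

### Uniform Taylor expansions

Let $\dot P(S)$ and $\dot E(S)$ be the derivatives at $g_0$, in the direction $S$, of $P_g(\gamma)$ and of $E_g=\operatorname{Ric}_g+Ng$.

**Lemma 5.** Let $g=g_0+S$ with $\varepsilon=\|S\|_{C^3}$ small. Uniformly in $\gamma$,
$$\begin{aligned}
P_g(\gamma)&=NL_0+\dot P(S)+O(\varepsilon^2L_0),\\
L_g(\gamma)&=L_0+\tfrac12\textstyle\int_\gamma S+O(\varepsilon^2L_0),\\
J_g(\gamma)&=NL_g(\gamma)-\tfrac12\textstyle\int_\gamma\dot E(S)+O(\varepsilon^2L_0).
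\end{aligned}$$

*Proof.* By (2), $P_g(\gamma)$ is the integral of $du_{\gamma^+}(g)$ over a segment of the axis of length $L_0$. So $P_g(\gamma)/L_0$ is holomorphic and bounded on a fixed complex ball, uniformly in $\gamma$. Cauchy's estimates give the first line.

Let $c$ be the $\gamma$-invariant $g$-geodesic, parametrized by $g_0$-arclength. Its $g_0$-acceleration is $O(\varepsilon)$. The components of $z=(\sinh r)\vartheta\in\mathbb R^N$ satisfy $\nabla^2z_i=z_ig_0$. Hence, along $c$,
$$z''=z+O(\varepsilon\cosh r).$$
At a maximum of the periodic function $|z|^2$, this gives $\tanh r=O(\varepsilon)$. Therefore $z$ and $z''$, and hence $z'$, are $O(\varepsilon)$ everywhere. It follows that $t'=1+O(\varepsilon^2)$.

So one period of $c$ has $g_0$-length $L_0(1+O(\varepsilon^2))$. For every $C^1$ tensor $E$ on $M$, we also get
$$\int_cE(c',c')\,ds=\int_\gamma E+O(\varepsilon\|E\|_{C^1}L_0).\tag{3}$$
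Expanding $L_g=\int_c\sqrt{1+S(c',c')}\,ds$ and using (3) gives the second line.

Now use $g$-arclength on $c$. We have $J_g=\int_c\operatorname{tr}U$, where $U$ is the unstable solution of the Riccati equation $U'+U^2+R=0$. Curvature comparison gives $U=\mathrm{Id}+O(\varepsilon)$, so
$$\operatorname{tr}U^2=2\operatorname{tr}U-N+O(\varepsilon^2).$$
Integrating the trace of the Riccati equation over one period gives
$$J_g=NL_g-\tfrac12\int_cE_g+O(\varepsilon^2L_0).$$
Finally, $\|E_g\|_{C^1}=O(\varepsilon)$ and $E_g=\dot E(S)+O(\varepsilon^2)$ uniformly. The third line follows from (3). ∎

We write $\dot L$ and $\dot J$ for the linear terms of $L_g$ and $J_g$.

### The linear terms

Call a tensor *TT* if it is trace free and divergence free. The operator $\Lambda=\nabla^*\nabla-2$ preserves TT tensors. For such a tensor $T$, integration by parts gives
$$0\le\tfrac12\|\nabla_iT_{jl}-\nabla_jT_{il}\|_{L^2}^2=\|\nabla T\|_{L^2}^2-n\|T\|_{L^2}^2 .$$
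Thus $\Lambda\ge n-2\ge1$ on TT tensors.

The standard variation formulas for the Ricci tensor [Be, Chapter 1] read
$$\dot E(T)=\tfrac12\Lambda T,\qquad \dot E(\varphi g_0)=-\tfrac{N-1}2\nabla^2\varphi+\big(N\varphi-\tfrac12\Delta\varphi\big)g_0 .$$
Suppose $\Lambda T=\lambda T$ and $-\Delta\varphi=\lambda\varphi$. Lemma 5 then gives
$$\dot J(T)=\Big(\frac N2-\frac\lambda4\Big)\int_\gamma T,\qquad \dot J(\varphi g_0)=-\frac\lambda4\int_\gamma\varphi .\tag{4}$$

Unlike $\dot L$ and $\dot J$, the functional $\dot P$ is not supported on the closed geodesic. On eigentensors, however, it is a multiple of the integral over that geodesic. For $\lambda\ge0$ define
$$F(\lambda)=\prod_{j=N+1}^\infty\Big(1+\frac{\lambda}{2j(2j-N)}\Big)^{-1}.$$

**Proposition 6.** If $T$ is TT with $\Lambda T=\lambda T$, then
$$\dot P(T)=\frac N2F(\lambda)\int_\gamma T .$$
If $-\Delta\varphi=\lambda\varphi$, then
$$\dot P(\varphi g_0)=-\frac N2\,\frac{(N-1)\lambda}{\lambda+2N^2}\,F(\lambda)\int_\gamma\varphi .$$

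*Proof.* We work on the cylinder $Y=X/\langle\gamma\rangle$.

*Step 1: radial integrals.* Let $\phi_\lambda$ be the regular solution of
$$\phi''+\big(\tanh r+(N-1)\coth r\big)\phi'+\lambda\phi=0,\qquad\phi(0)=1 .$$
We have $\phi_0=1$. The quantity $\phi'^2+\lambda\phi^2$ is nonincreasing, so $|\phi_\lambda|\le1$ and $\phi_\lambda'$ is bounded. For integers $j\ge N$ put
$$Q_j(\lambda)=|S^{N-1}|\int_0^\infty\phi_\lambda(r)(\cosh r)^{1-2j}(\sinh r)^{N-1}\,dr .$$

Let $\psi$ be a smooth function on $Y$ with $-\Delta\psi=\lambda\psi$. Its average over $t$ and $\vartheta$ is a regular solution of the radial equation. Whenever the integral on the left converges absolutely, this gives
$$\int_Y\psi\,(\cosh r)^{-2j}=Q_j(\lambda)\int_\gamma\psi .\tag{5}$$

Direct calculation shows that
$$\Delta(\cosh r)^{-2j}=2j(2j-N)(\cosh r)^{-2j}-4j^2(\cosh r)^{-2j-2}.$$
Integrating against $\phi_\lambda$, we obtain
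$$\big(\lambda+2j(2j-N)\big)Q_j(\lambda)=4j^2Q_{j+1}(\lambda).\tag{6}$$
As $j\to\infty$ the normalized weights concentrate at $r=0$, so $Q_j(\lambda)/Q_j(0)\to1$. Iterating (6) gives
$$Q_{N+1}(\lambda)=F(\lambda)\,Q_{N+1}(0).\tag{7}$$

*Step 2: a flux formula.* Put $V_\pm=e^{\mp t}\cosh r$. These functions satisfy $\nabla^2V_\pm=V_\pm g_0$ and $|\nabla V_\pm|=V_\pm$. Up to constant factors, $k_\pm=V_\pm^{-N}$ are the Martin kernels at the two ends of the axis. Their product is $k_+k_-=(\cosh r)^{-2N}$.

Let $w$ be the derivative of $u_{\gamma^+}(g)$ at $g_0$ in the direction $S$. It has bounded gradient and satisfies $w\circ\gamma=w+\dot P(S)$. Differentiating $\Delta_ge^u=0$ gives
$$k_+A_{\gamma^+}w=-\operatorname{div}(\hat S\nabla k_+),\qquad \hat S=\tfrac12(\operatorname{tr}S)g_0-S .$$
Multiply by $k_-$ and use
$$k_-\nabla k_+-k_+\nabla k_-=2N(\cosh r)^{-2N-2}\partial_t .$$
The result is
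$$\operatorname{div}(k_+k_-\nabla w)+2N(\cosh r)^{-2N-2}\partial_tw=-\operatorname{div}(k_-\hat S\nabla k_+)+\hat S(\nabla k_+,\nabla k_-).$$
The two vector fields under the divergences descend to $Y$ and are $O(e^{-2Nr})$. The level sets of $r$ have area $O(e^{Nr})$, so both divergences integrate to zero. Integrating $\partial_tw$ over $[0,L_0]\times S^{N-1}$ gives $|S^{N-1}|\dot P(S)$. Therefore
$$2NQ_{N+1}(0)\,\dot P(S)=\int_Y\hat S(\nabla k_+,\nabla k_-).\tag{8}$$

*Step 3: TT tensors.* The function $\psi=-T(\nabla V_+,\nabla V_-)$ descends to $Y$ and is $O(\cosh^2r)$. On the axis it equals $T(\dot\gamma,\dot\gamma)$.

Compute $\Delta\psi$ using $\nabla^2V_\pm=V_\pm g_0$. The terms containing $\operatorname{div}T$ or $\operatorname{tr}T$ vanish, leaving
$$\Delta\psi=(\nabla^*\nabla T-2T)(\nabla V_+,\nabla V_-)=-\lambda\psi .$$
For $S=T$, the integrand in (8) is $N^2(\cosh r)^{-2N-2}\psi$, which is integrable. Equations (5) and (7) give the first formula.

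*Step 4: conformal tensors.* For $S=\varphi g_0$ we have $\hat S=\frac{N-1}2\varphi g_0$. Since $2\langle\nabla k_+,\nabla k_-\rangle=\Delta(k_+k_-)$, integration by parts and (5) turn the right side of (8) into
$$-\frac{(N-1)\lambda}4\,Q_N(\lambda)\int_\gamma\varphi .$$
By (6), $Q_N(\lambda)=4N^2Q_{N+1}(\lambda)/(\lambda+2N^2)$. The second formula now follows from (7). ∎

### The multipliers do not vanish

Define
$$\mathcal D_1=N\dot L-\dot P,\qquad \mathcal D_2=\dot P-\dot J .$$
By (4) and Proposition 6, on eigentensors we have
$$\mathcal D_i(T)=a_i(\lambda)\int_\gamma T,\qquad \mathcal D_i(\varphi g_0)=b_i(\lambda)\int_\gamma\varphi,\tag{9}$$
where
$$\begin{aligned}
a_1&=\frac N2(1-F), & b_1&=\frac N2\Big(1+\frac{(N-1)\lambda}{\lambda+2N^2}F\Big),\\
a_2&=\frac\lambda4-\frac N2(1-F),\qquad & b_2&=\frac\lambda4\Big(1-\frac{2N(N-1)}{\lambda+2N^2}F\Big).
\end{aligned}$$
All four functions are $O(1+\lambda)$. The function $F$ is positive and strictly decreasing, with $F(0)=1$. Moreover,
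$$1-F(\lambda)\le\sum_{j>N}\frac\lambda{2j(2j-N)}\le\int_N^\infty\frac{\lambda\,dx}{2x(2x-N)}=\frac{\lambda\log2}{2N}.$$
It follows that
$$a_1\ge\frac N2\big(1-F(1)\big)>0\ \ (\lambda\ge1),\qquad b_1\ge\frac N2,\qquad a_2\ge\frac{1-\log2}4\,\lambda,\qquad b_2\ge\frac\lambda{4N}.\tag{10}$$
The only zero on the relevant spectra is $b_2(0)$, which corresponds to rescaling the metric.

## 5. Proof of Theorem 1

We use three known facts about the closed hyperbolic manifold $(M,g_0)$.

**(F5) Solenoidal gauge** [CDS, Theorem 2.1]. Let $q\ge2$. If $g$ is sufficiently close to $g_0$ in $C^{q,1/2}$, there is a diffeomorphism $\Phi$ close to the identity such that $\Phi^*g-g_0$ is divergence free. The $C^{q,1/2}$ norm of this tensor tends to $0$ as $g\to g_0$.

**(F6) York decomposition** [Yo]. Every symmetric $2$-tensor of class $H^s$, $s\ge0$, is uniquely of the form
$$T+\varphi g_0+\operatorname{Lie}_Zg_0$$
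with $T$ TT. The three projections are bounded on $H^s$. The $L^2$-orthogonal projection $\Pi$ onto divergence free tensors is also bounded on $H^s$, and its kernel consists of the tensors $\operatorname{Lie}_Zg_0$.

**(F7) Stability of the X-ray transform** ([GoL, §1.2], with injectivity from [CS]). Put $\|If\|_\infty=\sup_\gamma|\int_\gamma f|/L_{g_0}(\gamma)$. There are $C>0$ and $\beta\in(0,1)$ such that every divergence free symmetric $2$-tensor $f\in C^{0,1/2}$ satisfies
$$\|f\|_{C^0}\le C\|If\|_\infty^{\beta}\,\|f\|_{C^{0,1/2}}^{1-\beta}.$$

Define
$$\delta_1(g)=\sup_{\gamma\ne1}\frac{|\mathsf v(g)L_g(\gamma)-P_g(\gamma)|}{L_{g_0}(\gamma)},\qquad \delta_2(g)=\sup_{\gamma\ne1}\frac{|P_g(\gamma)-J_g(\gamma)|}{L_{g_0}(\gamma)} .$$

**Theorem 7.** There are $m\in\mathbb N$ and $\varepsilon_0,C>0$ with the following property. For each $i\in\{1,2\}$ and each smooth $g$ with $\|g-g_0\|_{C^m}<\varepsilon_0$, there are $c>0$ and a diffeomorphism $\Phi$ such that
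$$\|\Phi^*(cg)-g_0\|_{L^2}\le C\,\delta_i(g)^\beta .$$

*Proof.* Fix integers $p>n/2+3$ and $q\ge p(1+\beta)/\beta$, and let $m=q+1$.

If $i=1$, choose $c$ so that $\mathsf v(cg)=N$. If $i=2$, choose $c$ so that $cg$ and $g_0$ have the same volume. In both cases $c\to1$ as $g\to g_0$ in $C^0$.

Apply (F5) to $cg$ and put $S=\Phi^*(cg)-g_0$. Then $S$ is divergence free, and $\|S\|_{H^q}$ is as small as we wish when $\varepsilon_0$ is small. By invariance, $\delta_i(g_0+S)=\delta_i(g)=:\delta$.

Decompose $S=T+\varphi g_0+\operatorname{Lie}_Zg_0$ as in (F6). Using the spectral theorem, define
$$f=a_i(\Lambda)T+\big(b_i(-\Delta)\varphi\big)g_0 .$$
The functional $\mathcal D_i$ vanishes on Lie derivatives of $g_0$, by diffeomorphism invariance. The eigenfunction expansions of $T$ and $\varphi$ converge in $H^p\subset C^3$. Thus (9) gives $\mathcal D_i(S)=\int_\gamma f$ for every $\gamma$.

Lie derivatives of $g_0$ integrate to zero over closed geodesics. Hence Lemma 5 gives
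$$\|I\Pi f\|_\infty=\|If\|_\infty\le\delta+C\|S\|_{H^p}^2 .$$
Since the multipliers are $O(1+\lambda)$, we also have
$$\|\Pi f\|_{C^{0,1/2}}\le C\|f\|_{H^{p-2}}\le C\|S\|_{H^p}.$$
By (F7) and the smallness of $S$,
$$\|\Pi f\|_{L^2}\le C\delta^\beta+C\|S\|_{H^p}^{1+\beta}.\tag{11}$$

The tensors $\Pi f$ and $f$ have the same TT and conformal components. So (F6) gives
$$\|a_i(\Lambda)T\|_{L^2}+\|b_i(-\Delta)\varphi\|_{L^2}\le C\|\Pi f\|_{L^2}.$$
By (10) and $\Lambda\ge1$, the left side controls $\|T\|_{L^2}$ and $\|\varphi\|_{L^2}$, except for the mean of $\varphi$ when $i=2$. In that case the volume normalization gives
$$n\int_M\varphi=\int_M\operatorname{tr}S=O(\|S\|_{C^0}^2).$$
Since $S=\Pi(T+\varphi g_0)$, in both cases (11) yields
$$\|S\|_{L^2}\le C\delta^\beta+C\|S\|_{H^p}^{1+\beta}.$$

By the choice of $q$, interpolation gives
$$\|S\|_{H^p}^{1+\beta}\le C\|S\|_{L^2}\|S\|_{H^q}^{\beta}.$$
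For small $\varepsilon_0$ this term is absorbed into the left side. Therefore $\|S\|_{L^2}\le C\delta^\beta$. ∎

*Proof of Theorem 1.* By (F4), condition 1 gives $\delta_1(g)=0$ and condition 2 gives $\delta_2(g)=0$. In either case Theorem 7 shows that $g$ is homothetic to $g_0$, so it has constant curvature. Conversely, the three classes coincide in constant curvature. ∎
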